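\documentclass{article}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{mathptmx}

\newcommand{\Pro}{\mathbf{P}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\M}{\overline{M}}
\newcommand{\mult}{\operatorname{mult}}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}


\begin{document}

\title{Pluricanonical maps of the moduli space of curves\footnote{2020MSC: 14H10, 14E05}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In all large genera, the $m$-canonical map of the moduli space of curves is birational for $m\geq 11$, and the $m$th plurigenus is positive for $m\geq 8$. Hence a single $m$ gives a birational map in every genus in which the space is of general type.
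\end{abstract}

We work over the complex numbers, and subvarieties are closed and irreducible.

By theorems of Harris, Mumford and Eisenbud \cite{hm,eh}, the moduli space $\M_g$ of stable curves is of general type for $g\geq 24$. Farkas, Jensen and Payne \cite{fjp} added the genera $22$ and $23$. The classical proof multiplies the equation of a divisor of small slope by sections of an ample bundle, and the resulting pluricanonical forms have very high degree. In genus $25$, for instance, the divisor of $13$-gonal curves has class $379848\lambda-58786\delta_0-\cdots$, so an $m$-canonical form vanishing on it has $m\geq 29220$. These numbers grow exponentially with the genus.

The question remains how large $m$ must be for the $m$-canonical map of $\M_g$ to be birational. Hacon--McKernan, Takayama and Tsuji \cite{hmc,tak,tsu} give a bound for all varieties of general type of a given dimension, but any such bound is at least doubly exponential in the dimension \cite{etw}. The effective results of Angehrn--Siu, Koll\'ar and Helmke \cite{as,kol,hel} on adjoint bundles also depend on the dimension. We know of no earlier bound for $\M_g$ which is independent of $g$, even for the existence of one nonzero form.

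We show here that $m=11$ is enough for birationality, and $m=8$ for existence, once $g$ is large. The main work is a lower bound for the degrees of all subvarieties through a very general rational curve with $g$ nodes. This is Castelnuovo's degeneration, familiar from the proof of the Brill--Noether theorem by Griffiths and Harris \cite{gh}. The bounds grow quickly enough with $g$ to offset the $3g-3$ steps of Helmke's induction.

\section{Preparation on divisors}

Divisor classes have rational coefficients and the usual normalization from the moduli stack. Degrees and multiplicities of subvarieties are taken on the coarse space. We use the classes $\lambda$, $\delta=\sum\delta_i$, $\psi_i$ and the Arbarello--Cornalba class $\kappa$; see \cite{acg} for the following facts. The class $\kappa$ is ample, $\lambda$ is semiample, and $\psi_i$ is nef. Both $\kappa$ and $\lambda$ are compatible with the gluing maps. On $\M_{h,n}$, the class $\kappa$ is the sum of $\psi_n$ and the pullback of $\kappa$ from $\M_{h,n-1}$. On $\M_g$ we have $\kappa=12\lambda-\delta$. Throughout,
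\[
H=\left(11+\frac1g\right)\lambda-\delta=\kappa-\left(1-\frac1g\right)\lambda .
\]
This class is ample on $\M_g$ by Cornalba and Harris \cite{ch}.

Two standard properties of multiplicity will be used often. First, if a Cartier divisor on a variety $Z$ has a local equation in $\mathfrak m_{Z,p}^k$, then its cycle has multiplicity at least $k\mult_pZ$ at $p$. Second, $\mult_pZ$ is upper semicontinuous as the point $p$ and the effective cycle $Z$ vary together.

\begin{lemma}[Small Slope]\label{slope}
For $h\geq 6$ there is an effective $\Q$-divisor $D_h$ on $\M_h$ of class $(6+14/h)\lambda-\delta$ whose support does not contain the general irreducible rational curve with $h$ nodes.
\end{lemma}

\begin{proof}
For odd $h$ let $D$ be the divisor of curves with a pencil of degree $(h+1)/2$. For $h=2k-2$ let $D$ be the divisor of curves with a pencil of degree $k$ violating Petri's condition. By \cite{hm,eh}, the class of $D$ is a positive multiple of $a\lambda-\sum b_i\delta_i$, where $b_i\geq b_0$ and $(a,b_0,b_1)$ is
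\[
\left(h+3,\ \tfrac{h+1}{6},\ h-1\right)\quad\mbox{or}\quad
\left(6k^2+k-6,\ k(k-1),\ (2k-3)(3k-2)\right),
\]
respectively. In both cases $a/b_0\leq 6+14/h$ and $a-12b_0+b_1=0$.

By \cite{ehp}, some tree of rational curves with $h$ smooth elliptic tails is not a limit of smooth curves violating Petri's condition. It therefore lies outside $D$. Varying its tails gives a map $(\M_{1,1})^h\to\M_h$. The pullback of $D$ is effective, and it has degree zero on each factor because $a-12b_0+b_1=0$. So it is empty, and we may make all the tails nodal without entering $D$. Smoothing the separating nodes now gives irreducible rational curves with $h$ nodes outside $D$.

To get $D_h$, rescale $D$ and add nonnegative multiples of the $\delta_i$ with $i\geq1$ and of a general member of a free multiple of $\lambda$.
\end{proof}

Let $g\geq 4$. Fix a projective resolution $\pi:X\to\M_g$ which is an isomorphism over the smooth locus $U$, and write $H$ also for $\pi^*H$. Pluricanonical forms and maps of $\M_g$ are those of $X$. Since $\M_g$ is $\Q$-factorial, there is an effective exceptional $\Q$-divisor $E$ such that $H-E$ is ample on $X$.

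\begin{lemma}\label{transfer}
Suppose that $r(13\lambda-2\delta)\sim_\Q aH+G$, with $r,a>0$ and $G$ effective. Then $rK_X\sim_\Q aH+F$, where $F$ is effective and agrees with $G$ on the locus of curves without automorphisms.
\end{lemma}

\begin{proof}
The boundary divisor $\delta_1$ is covered by pencils of elliptic tails, on which $(\lambda,\delta_0,\delta_1)=(1,12,-1)$ and the other $\delta_i$ vanish. The degree of $G$ on such a pencil is at most $-9r$, so $G-r\delta_1$ is effective.

Harris and Mumford \cite{hm} show that the canonical class of $\M_g$ is $13\lambda-2\delta-\delta_1$, and that pluricanonical forms on $U$ extend to $X$. For $k$ sufficiently divisible and $A\in|kaH|$, the divisor $A+k(G-r\delta_1)$ therefore belongs to a $kr$-canonical form which is regular on $X$. Its divisor on $X$ is $\pi^*A+kF$, with $F$ independent of $A$. Since $|kaH|$ is free, $F$ is effective.
\end{proof}

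\begin{lemma}[Specialization]\label{spec}
Let a finite group $\Gamma$ act on a projective variety $V$, let $L$ be ample, and put $\mu_p(Z)=\sum_{\gamma\in\Gamma}\mult_{\gamma p}Z$. Suppose that at one point $p$ we have $L^d\cdot Z\geq c\,\mu_p(Z)$ for all subvarieties $Z$ of dimension $d$. Then the same holds at a very general point.
\end{lemma}

\begin{proof}
The inequality at $p$ extends to effective cycles. Given $\ell$ and $\mu$, consider the points $p'$ for which some effective $d$-cycle $Z$ has $L^d\cdot Z=\ell$ and $\mu_{p'}(Z)\geq\mu$. They form a closed set, by semicontinuity and the properness of the Chow variety. If $\ell<c\mu$, this set does not contain $p$. Only countably many pairs $(\ell,\mu)$ occur.
\end{proof}

\section{Rational curves with paired points}

In this section we estimate degrees inside the locus of rational curves with $g$ nodes. Birationally, this locus is the quotient of $\M_{0,2g}$ by the group of order $2^gg!$ which permutes $g$ pairs of points. We start with labelled points, and deal with the group afterwards.

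Write $\psi^{(j)}$ for the pullback to $\M_{0,n}$ of the class $\psi_j$ on $\M_{0,j}$. Write $B_k$ for the sum of the boundary divisors which separate $k$ points from the other $n-k$. Then
\begin{equation}\label{kappa}
\kappa=\sum_{j=4}^n\psi^{(j)}=\sum_{2\leq k\leq n/2}\frac{(k-1)(n-k-1)}{n-1}\,B_k .
\end{equation}

\begin{lemma}\label{one}
Let $n\geq 9$, and let $Z\subset\M_{0,n}$ be a subvariety of dimension $d\geq1$ through an interior point $y$. Then
\[
\kappa^d\cdot Z\geq\left(d\,n^{1/3}/4\right)^d\mult_yZ .
\]
\end{lemma}

\begin{proof}
Put $\rho=(\kappa^d\cdot Z/\mult_yZ)^{1/d}$. We give two bounds for $\rho$.

Let $C$ be a curve through $y$. Number the points so that the cross ratio of the first four is not constant on $C$. By Kapranov \cite{kap}, $\psi_j$ defines a morphism $\M_{0,j}\to\Pro^{j-3}$ which is injective on the interior, so it does not contract the image of $C$. A general hyperplane through the image of $y$ shows that $\psi^{(j)}\cdot C\geq\mult_yC$. By (\ref{kappa}), the Seshadri constant of $\kappa$ at $y$ is at least $n-3$. Hence $\rho\geq n-3$ \cite[Proposition 5.1.9]{laz}.

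Next, taking cross ratios with the first three points gives a morphism $\M_{0,n}\to(\Pro^1)^{n-3}$ which is an isomorphism near $y$. For a set $I$ of $d$ factors, let $\nu_I$ be the degree of $Z\to(\Pro^1)^I$, taken to be zero if this map is not dominant. The torus fixing the image of $y$ degenerates the image of $Z$ to an invariant cycle. This cycle is a sum of $\sum_I\nu_I$ smooth varieties, each a product of lines and points. So $\mult_yZ\leq\sum_I\nu_I$, and for some $I$ we have
\[
\nu_I\geq\binom nd^{-1}\mult_yZ\geq\left(\frac d{3n}\right)^d\mult_yZ .
\]
Renumber so that $I=\{4,\ldots,d+3\}$. The class $\psi_j$ has degree $j-3$ on the fibres of $\M_{0,j}\to\M_{0,j-1}$. All the $\psi^{(j)}$ are nef, so
\[
\kappa^d\cdot Z\geq d!\,\psi^{(4)}\cdots\psi^{(d+3)}\cdot Z=(d!)^2\nu_I .
\]
Since $d!\geq(d/3)^d$, this gives $\rho\geq d^3/(27n)$.

Together the two bounds give $\rho^3\geq(n-3)^2d^3/(27n)\geq d^3n/64$.
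\end{proof}

For the rest of the paper $g\geq 81$. In this section we put $\alpha=g^{1/6}/4$.

\begin{lemma}[Products]\label{prod}
Let $P=\prod\M_{0,n_i}$ with all $n_i\geq\sqrt g$, and let $\kappa$ be the sum of the classes $\kappa$ of the factors. A subvariety $Z\subset P$ of dimension $d$ through an interior point $y$ satisfies $\kappa^d\cdot Z\geq\alpha^dd!\mult_yZ$.
\end{lemma}

\begin{proof}
Let $Z_i$ and $y_i$ be the projections of $Z$ and $y$, and let $d_i=\dim Z_i$. Then $\sum d_i\geq d$. Fix a positive rational number $\alpha'<\alpha$. By Lemma \ref{one} and asymptotic Riemann--Roch, for $k$ large and divisible there is a nonzero section of $k\kappa$ on $Z_i$ vanishing to order at least $k\alpha'd_i$ at $y_i$.

The product of these sections, pulled back to $Z$, gives an effective $\Q$-divisor $W$ on $Z$ of class $\kappa$ with $\mult_yW\geq\alpha'd\mult_yZ$. Now $\kappa^d\cdot Z=\kappa^{d-1}\cdot W$. Apply induction on $d$ to the components of $W$ through $y$, and let $\alpha'$ tend to $\alpha$.
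\end{proof}

Divide $2g$ labels into $g$ pairs, and let $\Gamma$ be the group of permutations which carry pairs to pairs. Put $r_0=1$ and
\[
r_d=\left(d\,g^{1/6}/48\right)^d\qquad(d\geq1).
\]

\begin{proposition}[Orbit Bound]\label{orbit}
If $y\in\M_{0,2g}$ is very general, then every subvariety $Z\subset\M_{0,2g}$ of dimension $d\geq1$ satisfies
\[
\kappa^d\cdot Z\geq r_d\sum_{\gamma\in\Gamma}\mult_{\gamma y}Z .
\]
\end{proposition}

\begin{proof}
By Specialization it is enough to find one such point. We take it in a boundary stratum which has almost no symmetry.

Let $v$ be minimal with $\binom v2\geq g$. Then $\binom v2-g<v-1$, so deleting a path from the complete graph on $v$ vertices leaves a simple graph with $g$ edges. All its valences are at least $v-3\geq\sqrt g$. Take a chain of $v$ rational curves, one for each vertex. For each edge, put the two points of one pair on the curves corresponding to its ends. Let $y$ be the resulting point of $\M_{0,2g}$, and let $P$ be its closed stratum.

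An element of $\Gamma$ preserving $P$ either reverses the chain or fixes each of its members. In the second case it is trivial, because the graph has no loops or multiple edges. So each translate of $P$ contains $\gamma y$ for at most two elements $\gamma$.

Suppose that $Z$ meets the orbit of $y$. The general curve of $Z$ has $v-1-j$ nodes for some $j\geq0$. In the notation of Lemma \ref{spec}, we claim that
\begin{equation}\label{claim}
\kappa^d\cdot Z\geq\tfrac12\,\alpha^d\,\mu_y(Z)\min_{0\leq l\leq\min(j,d)}l!\,(d-l)!
\end{equation}
for all $d\geq 0$. If $j=0$, then $Z$ lies in a translate of $P$, and the claim follows from Lemma \ref{prod}.

Let $j\geq1$. The smallest closed stratum containing $Z$ is a product of spaces $\M_{0,n}$, and (\ref{kappa}) writes $\kappa$ there as an effective sum of boundary divisors. Let $W$ be the restriction of this sum to $Z$. Exactly $j$ of these divisors pass through any point of the orbit which lies on $Z$. Each of them has $k,n-k\geq\sqrt g$, so its coefficient is at least $(\sqrt g-1)/3\geq\alpha$. Thus $\mu_y(W)\geq\alpha j\mu_y(Z)$. The components of $W$ meeting the orbit have smaller $j$. Since $j\cdot l!\geq(l+1)!$ for $l<j$, the claim follows by induction.

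Finally, $l!\,(d-l)!\geq 2^{-d}d!$. So for $d\geq1$ the right side of (\ref{claim}) is at least $(d\alpha/12)^d\mu_y(Z)=r_d\,\mu_y(Z)$.
\end{proof}

\section{Genus reduction and statement of the Main Theorem}

Let $x\in\M_g$ be the curve obtained from a very general point $y\in\M_{0,2g}$ by gluing the two points of each pair. It has no automorphisms. Near $x$, the space $\M_g$ is smooth and its boundary is $t_1\cdots t_g=0$, where the local analytic coordinate $t_i$ smooths the $i$th node. For $6\leq h\leq g$, every curve obtained from $x$ by normalizing $g-h$ nodes lies outside $D_h$.

\begin{definition}
The general curve of a subvariety $Z\subset\M_g$ through $x$ is irreducible. Its geometric genus will be called the {\em level} of $Z$.
\end{definition}

We lower the level by intersecting with the boundary. The cost is measured by the following numbers. Put $f_1=(2g-3)/12$, and for $2\leq h\leq g$ put
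\[
s_h=\min\left\{10,\ 6+\frac{14}h\right\},\qquad
R_h=\frac{(g-1)^2}{(h-1)(2g-h-1)},\qquad
f_h=\frac{(12-s_h)R_h-1}{s_h}.
\]
On $\M_{h,2(g-h)}$, let $\beta$ be the pullback of the boundary divisor of $\M_h$, or of $\M_{1,1}$ if $h=1$. We keep the name $H$ for its pullback under the gluing map to $\M_g$. The use of the Hodge index theorem in the next lemma is in the spirit of Mumford's argument in \cite{mum}.

\begin{lemma}\label{hodge}
Consider a family of stable $2(g-h)$-pointed curves of genus $h\geq1$ over a smooth complete curve $T$. Suppose that its general fibre is smooth and, if $h\geq6$, lies outside $D_h$. Then $H\cdot T\geq f_h\,\beta\cdot T$.
\end{lemma}

\begin{proof}
We write each class for its degree on $T$. Note that $H\geq\kappa-\lambda$.

If $h=1$, then $\beta=12\lambda$. Forgetting the points one at a time writes $\kappa$ as a sum of $2g-2$ classes $\psi$, each of degree at least $\lambda$. So $H\geq(2g-3)\lambda=f_1\beta$.

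Let $h\geq2$. On the total space, let $L$ be the relative dualizing class plus the marked sections. Let $L_0$ be the pullback of the relative dualizing class of the unpointed stable model. Then $L^2=\kappa$ and $L_0^2=12\lambda-\beta$. The class $L$ is nef, and $L-L_0$ is effective because the stable model has canonical singularities. So $L\cdot L_0\leq\kappa$.

The class $(h-1)L-(g-1)L_0$ has degree zero on the fibres, so its square is nonpositive by the Hodge index theorem. Hence
\[
(g-1)^2L_0^2\leq2(h-1)(g-1)L\cdot L_0-(h-1)^2\kappa\leq(h-1)(2g-h-1)\kappa .
\]
That is, $\kappa\geq R_h(12\lambda-\beta)$.

We also have $\beta\leq s_h\lambda$. For $h\geq6$ this holds because $D_h$ has nonnegative degree on $T$. For $h\leq5$ it follows from the inequality $\beta\leq(8+4/h)\lambda$ of Cornalba--Harris and Xiao \cite{ch,xiao}. Therefore $H\geq(12R_h-1)\lambda-R_h\beta\geq f_h\beta$.
\end{proof}

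\begin{lemma}[Genus Reduction]\label{reduce}
Let $Z$ be a subvariety through $x$ of dimension $d$ and level $h\geq1$. There is an effective $(d-1)$-cycle $W$ with rational coefficients, whose components pass through $x$ and have level less than $h$, such that
\[
H^d\cdot Z\geq f_h\,H^{d-1}\cdot W\qquad\mbox{and}\qquad\mult_xW\geq h\mult_xZ .
\]
\end{lemma}

\begin{proof}
Choose a smooth projective variety $Y$, carrying a family of stable $2(g-h)$-pointed curves of genus $h$, such that gluing gives a generically finite surjection $\phi:Y\to Z$. The general fibre of the family is smooth. If $h\geq 6$ it lies outside $D_h$, since this is true of the fibres over $\phi^{-1}(x)$. In particular $\beta$ is an effective divisor on $Y$. Put $W=\phi_*\beta/\deg\phi$.

A multiple of $\phi^*H$ is free. Applying Lemma \ref{hodge} to the components of the intersection of $d-1$ general members gives the first inequality.

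On each analytic branch of $Z$ at $x$, exactly $g-h$ of the $t_i$ vanish identically. The curves near $x$ are irreducible, so over this branch $\beta$ is the divisor of the product of the other $h$ coordinates $t_i$. By the projection formula, $W$ is near $x$ the sum over the branches of the divisors of these products. This gives the second inequality. It also shows that the components of $W$ through $x$ have smaller level. The other components may be discarded.
\end{proof}

Put $q_h=hf_h$. For $1\leq d\leq3g-3$, define $\sigma_d>0$ by
\begin{equation}\label{sigma}
\sigma_d^d=\min\left\{q_{h_1}\cdots q_{h_l}\,r_e\ :\ l,e\geq0,\ \ l+e=d,\ \ g\geq h_1>\cdots>h_l\geq1\right\}.
\end{equation}

\begin{proposition}\label{degree}
Let $p$ be either $x$ or a very general point of $\M_g$. Every subvariety $Z$ of dimension $d\geq1$ through $p$ satisfies $H^d\cdot Z\geq\sigma_d^d\mult_pZ$. If $p=x$ and $Z$ has level zero, then $H^d\cdot Z\geq r_d\mult_xZ$.
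\end{proposition}

\begin{proof}
The gluing map $\M_{0,2g}\to\M_g$ is finite and pulls $H$ back to $\kappa$. Near $x$ it is an unramified covering of the locus $t_1=\cdots=t_g=0$, of degree $|\Gamma|$, and its fibre over $x$ is $\Gamma y$. If $Z$ has level zero, apply the Orbit Bound to the components of its preimage which meet $\Gamma y$, add the results, and divide by $|\Gamma|$. This proves the last statement.

Genus Reduction and induction on the level now give the first statement at $x$, with the minimum in (\ref{sigma}) restricted to $h_1$ at most the level of $Z$. Specialization, with the trivial group, gives it at a very general point.
\end{proof}

There are $3g-3$ of the numbers $\sigma_d$, but the sum of their reciprocals stays bounded.

\begin{lemma}[Summation]\label{sum}
For all large $g$ there are numbers $0<\tau_1\leq\cdots\leq\tau_{3g-3}$ such that $\sigma_d^d>2\tau_d^d$ for every $d$, and $\sum1/\tau_d<1.997$.
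\end{lemma}

\begin{proof}
We first estimate $q_h$. For $h\geq2$ we have $R_h\geq1$ and $s_h\leq10$, so $f_h\geq R_h/10$. Also
\[
hR_h\geq\frac{(g-1)^2}{2g-h-1}\geq\max\left\{\frac{g-1}2,\ \frac g{2-h/g}-2\right\}.
\]
Thus $q_h\geq g/48$, and this holds for $h=1$ too. For $h\geq5$ we have $f_h\geq(1-5/h)R_h-1/6$, so
\[
\frac{q_h}g\geq\varphi\left(\frac hg\right)-\frac7h,\qquad\mbox{where}\quad\varphi(t)=\frac1{2-t}-\frac t6 .
\]
The function $\varphi$ increases on $[0,1]$, with $\varphi(0)=1/2$ and $\varphi(3/4)>2/3$. So $q_h\geq(1/2-o(1))g$ for $h>\sqrt g$, and $q_h\geq2g/3$ for $h>3g/4$ when $g$ is large. Here and below, $o(1)$ depends only on $g$.

Put $\theta=g^{1/12}$, so that $r_e=(e\theta^2/48)^e$. We will use the elementary inequality $(e/A)^e\geq2^{-A}$, valid for $e\geq0$ and $A>0$. There are four ranges for $d$.
\begin{enumerate}
\item $d\leq g/\theta$. Each $q_h$ is at least $d\theta/48$, and $r_e\geq2^{-d}(d\theta/48)^e$. So $\sigma_d\geq d\theta/96$. Take $\tau_d=d\theta/200$.

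\item $g/\theta<d\leq7g/8$. Taking $A=48g/\theta^2$ gives $r_e\geq2^{-48d/\theta}g^e$. At most $\sqrt g=o(d)$ of the factors $q_h$ in (\ref{sigma}) have $h\leq\sqrt g$. So $\sigma_d\geq(1/2-o(1))g$. Take $\tau_d=0.499g$.

\item $7g/8<d\leq1.001g$. The estimates of the second range still hold, and at most $6d/7$ of the factors have $h\leq3g/4$. So $\sigma_d\geq\left(\frac12(\frac43)^{1/7}-o(1)\right)g$, where $\frac12(\frac43)^{1/7}>0.5209$. Take $\tau_d=0.52g$.

\item $d>1.001g$. Since $l\leq g$, we have $e>g/1000>d/3000$ and $r_e\geq(g\theta^2/48000)^e$. So $\sigma_d/g$ tends to infinity uniformly in this range. Take $\tau_d=10^4g$.
\end{enumerate}
In the last three ranges $2^{1/d}=1+o(1)$. Hence $\sigma_d^d>2\tau_d^d$ for all $d$ when $g$ is large. The first range contributes $O(\theta^{-1}\log g)$ to the sum, so
\[
\sum\frac1{\tau_d}\leq\frac{0.875}{0.499}+\frac{0.126}{0.52}+0.0002+o(1)<1.9961+o(1).\qedhere
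\]
\end{proof}

\begin{theorem}[Main Theorem]\label{main}
There is an integer $g_0$ such that, for all $g\geq g_0$ and all $m\geq11$, the $m$-canonical map of $\M_g$ is birational onto its image.
\end{theorem}

The $m$-canonical map of a fixed variety of general type is birational for all large $m$, and the theorem leaves out only finitely many genera. So we also obtain:

\begin{corollary}
There is an absolute constant $m_0$ such that the $m$-canonical map of $\M_g$ is birational whenever $m\geq m_0$ and $\M_g$ is of general type.
\end{corollary}

It remains to turn the degree bounds into pluricanonical forms.

\section{Proof of the Main Theorem}

We cut down log canonical centres as Angehrn and Siu do \cite{as,kol}. To keep the cost low we use the deficit of Ein and Helmke \cite{ein,hel}.

Let $\Delta$ be an effective $\Q$-divisor on $X$ which is log canonical (lc) at $p$. We count $X$ itself among its lc centres. There is a minimal lc centre $Z$ through $p$, contained in all the others through $p$ \cite{kaw}. Suppose that an effective $\Q$-divisor $B$ passes through $p$ and does not contain $Z$. Then the largest $s$ for which $\Delta+sB$ is lc at $p$ is a positive rational number, called the {\em threshold}. For this $s$, the minimal centre of $\Delta+sB$ at $p$ lies in $Z\cap B$.

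We also need inversion of adjunction for lc centres \cite{hac,fh}, in the following form. Let $Z$ be an lc centre of $\Delta$ through $p$, and let $f$ and $f'$ be regular functions near $p$ with the same nonzero restriction to $Z$. Then for $s\geq0$, the divisor $\Delta+s\operatorname{div}f$ is lc at $p$ if and only if $\Delta+s\operatorname{div}f'$ is. Indeed, the two pairs induce the same boundary b-divisor on $Z$.

\begin{definition}
The {\em deficit} $b_p(\Delta)$ is the supremum of $\mult_pG$ over the effective $\Q$-divisors $G$, defined near $p$, for which $\Delta+G$ is lc at $p$.
\end{definition}

\begin{lemma}[Ein, Helmke]\label{deficit}
Let $\Delta$ be lc at $p$, with minimal centre $Z$.
\begin{enumerate}
\item $b_p(\Delta)\leq\dim Z$.
\item Let $B=\frac1k\operatorname{div}f$ near $p$, where $f|_Z$ is nonzero and vanishes to order at least $k\tau$ at $p$. If $s\geq 0$ and $\Delta+sB$ is lc at $p$, then $b_p(\Delta+sB)\leq b_p(\Delta)-s\tau$.
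\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $\Delta+G$ is lc at $p$, and let $q=\mult_pG$. Then $(X,\Delta,\mathfrak m_z^q)$ is lc at $z$ for $z=p$, and hence for all $z$ near $p$ by semicontinuity. Over a general point $z$ of $Z$ there is a divisor with log discrepancy $\dim Z$ for $\Delta$. So $q\leq\dim Z$, which is the first part.

For the second part, choose $f'$ of order at least $k\tau$ at $p$ with $f'|_Z=f|_Z$. Suppose that $\Delta+sB+G$ is lc at $p$. Then $Z$ is an lc centre of $\Delta+G$, so $\Delta+G+\frac sk\operatorname{div}f'$ is lc at $p$ too. Hence $\mult_pG+s\tau\leq b_p(\Delta)$.
\end{proof}

The next proposition is Helmke's induction, carried out for two points and with a separate degree bound in each dimension.

\begin{proposition}[Separation]\label{sep}
Suppose that $(m-1)K_X\sim_\Q aH+F$ with $F$ effective. Let $\Sigma\subset U$ consist of one or two points at which $F$ is lc, with the same minimal centre $Z_0$, of dimension $N\geq1$. Let $0<\tau_1\leq\cdots\leq\tau_N$ satisfy $\sum1/\tau_d<a$. Suppose that
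\[
H^d\cdot Z>2\tau_d^d\mult_pZ
\]
for all $p\in\Sigma$ and all subvarieties $Z\subset Z_0$ through $p$ of dimension $d\geq1$. Then some $m$-canonical form is nonzero at exactly one point of $\Sigma$.
\end{proposition}

\begin{proof}
For $0\leq b\leq N$ put $\Phi(b)=\int_0^b du/\tau_{\lceil u\rceil}$, so that $\Phi(N)<a$. Call an effective $\Q$-divisor $\Delta\sim_\Q tH$ {\em good at $p$} if $F+\Delta$ is lc at $p$, its minimal centre there lies in $Z_0$, and
\[
t+\Phi\left(b_p(F+\Delta)\right)<a .
\]
We refer to that minimal centre as the centre of $\Delta$ at $p$. The zero divisor is good at each point of $\Sigma$.

{\bf Step 1}: {\em Cutting a centre.} Suppose that $\Delta$ is good at one point of $\Sigma$, or at both, with the same centre $Z$ of dimension $d\geq1$. By hypothesis, $H^d\cdot Z$ exceeds $\tau_d^d$ times the sum of the multiplicities of $Z$ at these points. So for $k$ large and divisible, $kH$ has a nonzero section on $\pi(Z)$ vanishing to order at least $k\tau_d$ at each of them. By Serre vanishing it extends to $\M_g$. Let $B\sim_\Q H$ be $1/k$ times the divisor of its pullback to $X$.

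Let $p$ be one of these points, and let $s_p$ be the threshold of $B$ for $F+\Delta$ at $p$. By Lemma \ref{deficit}, the deficit at $p$ is at most $d$, and adding $s_pB$ lowers it by at least $s_p\tau_d$. The slope of $\Phi$ on $[0,d]$ is at least $1/\tau_d$, so $\Phi$ drops by at least $s_p$. Thus $\Delta+s_pB$ is good at $p$, and its centre there is smaller than $Z$.

{\bf Step 2}: {\em Telling the points apart.} This step is needed only if $\Sigma=\{p,p'\}$. We find a divisor $\Delta$ which is good at one of the points, with $F+\Delta$ not lc at the other.

Start from zero, and apply Step 1 at both points. If $s_p>s_{p'}$, then $\Delta+s_pB$ is as required, and similarly if $s_{p'}>s_p$. If the thresholds are equal, the new divisor is good at both points. If its two centres agree, we repeat. This cannot continue indefinitely, since a common centre has positive dimension.

Suppose then that the centres $Z_p$ and $Z_{p'}$ differ, say $Z_p\not\subset Z_{p'}$. Add a small multiple of an effective divisor of class $H$ which contains $Z_{p'}$ but not $Z_p$. The result is still good at $p$, since the deficit does not increase, and its sum with $F$ is not lc at $p'$.

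{\bf Step 3}: {\em Isolating a point.} We now have $\Delta\sim_\Q tH$, good at $p$, with $F+\Delta$ not lc at the other point of $\Sigma$ if there is one. Repeating Step 1 at $p$ alone, we may assume that the centre is $\{p\}$.

For $k$ large and divisible, let $A$ be $1/k$ times a general member of $|kH|$ through $p$. Fix a rational number $\eta$ with $0<\eta<\min\{1,a-t\}$. Then $F+\Delta+\eta A$ is not lc at any point of $\Sigma$. For small rational $\epsilon>0$, neither is
\[
\Theta=(1-\epsilon)(F+\Delta)+\eta A+a'E,\qquad a'=a-(1-\epsilon)t-\eta .
\]
Near $p$, the divisor $(1-\epsilon)(F+\Delta)$ is Kawamata log terminal and $E$ is absent. By Bertini's theorem, $\Theta$ is Kawamata log terminal on a punctured neighbourhood of $p$. So the zero scheme of the multiplier ideal $\mathcal J(\Theta)$ contains $\Sigma$ and has $p$ as an isolated point.

Since $a'\geq a-t-\eta>0$, the class
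\[
(m-1)K_X-\Theta\sim_\Q a'(H-E)+\epsilon F
\]
is ample for small $\epsilon$. Nadel's vanishing theorem \cite[Theorem 9.4.8]{laz} gives $H^1(X,\mathcal O(mK_X)\otimes\mathcal J(\Theta))=0$. Hence some section of $mK_X$ is nonzero at $p$ and vanishes on the rest of the zero scheme.
\end{proof}

\begin{proof}[Proof of Main Theorem]
Comparing coefficients, we have
\[
13\lambda-2\delta\sim_\Q a_gH+(2-a_g)D_g,\qquad a_g=\frac{g-28}{5g-13}.
\]
Since $a_g$ tends to $1/5$, we may take $g$ so large that $10a_g>1.997$ and the Summation Lemma applies. Let $m\geq11$. By Lemma \ref{transfer}, $(m-1)K_X\sim_\Q aH+F$ with $F$ effective and $a=(m-1)a_g>1.997$.

Let $V$ be the complement in $X$ of a countable union of proper subvarieties, chosen so that $V$ lies in $U$, misses $F$, and consists of points at which the bound of Proposition \ref{degree} holds. At a point of $V$ the minimal centre of $F$ is $X$. With the numbers $\tau_d$ of the Summation Lemma, Separation therefore applies to any two distinct points of $V$.

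So the $m$-canonical map is injective on the part of $V$ where it is defined. A positive-dimensional fibre through a point of $V$ would contain other points of $V$, so the map is generically finite. A very general fibre is then contained in $V$, so the map has degree one.
\end{proof}

\section{Forms of lower degree}

If only one form is wanted, we can work at the curve $x$ itself. There the boundary of $\M_g$ accounts for $g$ steps of the induction at once.

\begin{theorem}\label{eight}
For all sufficiently large $g$ and all $m\geq8$, there is a nonzero $m$-canonical form on $\M_g$.
\end{theorem}

\begin{proof}
By the Main Theorem we may assume that $8\leq m\leq10$. We have
\[
(m-1)(13\lambda-2\delta)\sim_\Q aH+\delta+(2m-1-a)D_g,\qquad
a=\frac{(m-7)g-14(2m-1)}{5g-13},
\]
and $a$ tends to $(m-7)/5>0$. By Lemma \ref{transfer}, $(m-1)K_X\sim_\Q aH+F$ with $F$ effective. Since $D_g$ misses $x$, the divisor $F$ is $t_1\cdots t_g=0$ near $x$. So $F$ is lc at $x$,  and its minimal centre $Z_0$ is the closure of the locus of rational curves with $g$ nodes.

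Subvarieties of $Z_0$ through $x$ have level zero. By Proposition \ref{degree}, the degree hypothesis of Separation holds for $\Sigma=\{x\}$ with $\tau_d=d\,g^{1/6}/100$. The sum $\sum1/\tau_d$ is $O(g^{-1/6}\log g)$, which is less than $a$ for large $g$. Hence some $m$-canonical form is nonzero at $x$.
\end{proof}

\begin{remark}
We do not claim that $11$ and $8$ are the best possible values. Both depend on the number $6$ in Lemma \ref{slope}: for example, $8$ is the least $m$ with $13(m-1)>6(2m-1)$. The genus $g_0$ could be computed from the proofs, but it would be enormous, and we have not tried to reduce it. Finally, the method needs $(m-1)K_X$ to be big, so it says nothing about the geometric genus of $\M_g$.
\end{remark}

\end{document}
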